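\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Stable minimal surfaces in positively curved K\"ahler manifolds and holomorphicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathbf E}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\maketitle

\section{\bf Introduction}
Two classical theorems say that positive curvature forces a stable minimal
surface in a K\"ahler manifold to be a complex curve. Lawson and Simons [LS]
proved that every closed stable minimal submanifold of $\CP^n$, with the
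Fubini--Study metric, is complex. Siu and Yau [SY], in their proof of the
Frankel conjecture, showed that a stable minimal two-sphere in a K\"ahler
manifold of positive bisectional curvature is holomorphic or antiholomorphic.
The first theorem allows any topology but only one metric. The second allows
any positively curved metric but only one topology. This raises the question
of whether they have a common generalization: {\it is every closed stable
minimal surface in a compact K\"ahler manifold of positive bisectional
curvature a complex curve?} One can ask the same about stable harmonic maps
of Riemann surfaces, and about stable submanifolds of higher dimension.

There is evidence in favor. The argument of [SY] also works for tori.
Stable harmonic maps from closed Riemann surfaces of any genus into compact
irreducible Hermitian symmetric spaces are holomorphic or antiholomorphic
[BBdB]. The counterexamples to ``stable implies holomorphic'' that we know of
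lie in manifolds without the required positivity: flat tori [AM], Euclidean
space [AMP], K3 surfaces [MW] and certain K\"ahler--Einstein Fano manifolds
[AN]. For recent positive results on related problems see [FS], [ST] and [LW].
As far as we know, the question has remained open in every genus greater
than one.

In this paper we show that the answer is no. For each $n\geq 19$ we construct
a K\"ahler metric on $\CP^n$ which has an embedded, strictly stable minimal
surface of genus two with no complex tangent plane. The metric has positive
sectional curvature, and in fact its curvature operator is positive on
$(1,1)$-forms. Genus two is the least possible. There are immersed examples
of every higher genus in one fixed dimension, and there are embedded, strictly
stable, totally real minimal tori of every dimension $d\geq 3$. Because the
examples are strictly stable, they persist on open sets of metrics.

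There is a parallel question in Riemannian geometry. The round sphere has no
stable minimal submanifolds [LS], and a manifold of dimension at least four
with positive curvature operator has no stable minimal two-spheres [MM].
Stable minimal submanifolds do occur in Berger spheres of positive sectional
curvature [TU], and stable tori occur in some manifolds of positive isotropic
curvature that are not simply connected (see [FS]). Our construction gives
metrics of positive curvature operator on spheres which have strictly stable,
closed, oriented minimal surfaces of any prescribed genus $g\geq 2$.

The strategy resembles that of Micallef and Wolfson [MW]. They could not verify the
inequality they needed on a smooth K3 surface, so they proved it on an orbifold
at the boundary of the space of Ricci-flat metrics, for a surface avoiding the
singular point, and then desingularized. We do the same at the boundary of the
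space of positively curved metrics. Our orbifolds are quotients of $\CP^n$ by
large finite subgroups of its torus. Two ideas are borrowed. The use of
Noether's theorem to control Jacobi fields in flat tori is from [AM]. The
logarithmic cut-off in Lemma \ref{lem:local} is an instance of Gromov's local
flexibility, proved in general by B\"ar and Hanke [BH].

\section{\bf Preliminaries}
Here we fix terminology and collect the facts about toric metrics, algebraic
curves and spherical designs that we need.

A minimal immersion of a closed manifold is {\it stable} if the second
variation of volume is nonnegative on normal vector fields, and
{\it strictly stable} if it is positive definite. An immersion into a complex
manifold is {\it totally real} if no tangent space contains a complex line.
A K\"ahler metric has {\it positive K\"ahler curvature operator} if
$$\sum R_{j\bar k l\bar q}\,\gamma^{jk}\gamma^{lq}>0$$
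for every nonzero Hermitian matrix $\gamma$. This is an open condition.
It implies that the sectional curvature is positive, since the $(1,1)$-part of
a nonzero real decomposable two-vector is nonzero. It therefore also implies
that the bisectional curvature is positive.

\medskip
For toric K\"ahler metrics see [G] and [A]. Put $N=n+1$ and
$$\Delta=\{y\in\R^N: y_i>0,\ \textstyle\sum y_i=1\},\qquad
V=\{v\in\R^N:\textstyle\sum v_i=0\}.$$
Let $\ft=\R^N/\R(1,\dots,1)=V^*$. Let $\hat\Lambda=4\pi\Z^N$ and let $\Lambda$
be its image in $\ft$. If $u$ is a function on an open subset of $\Delta$ with
positive definite Hessian, then $H=(D^2u)^{-1}$ is a family of inner products
on $\ft$, which we also regard as maps $\ft\to V$. The metric
$$g_u=D^2u(dy,dy)+H(d\theta,d\theta),\qquad \theta\in\ft,$$
is K\"ahler and invariant under translation in $\theta$. The fibers
$y=\mathrm{const}$ are lagrangian. Holomorphic coordinates are given by
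$x+\sqrt{-1}\,\theta$, where $x=Du(y)$.

If $\varphi(x)$ is the Legendre transform of $u$ then $H_{jk}=\varphi_{jk}$,
and the usual formula for K\"ahler curvature reads
$$\cR_{jklq}:=8R_{j\bar kl\bar q}
=-\varphi_{jklq}+\sum\varphi^{rs}\varphi_{jlr}\varphi_{kqs}.$$
Substituting $dy=H\,dx$ turns this into
\begin{equation}\label{eq:curv}
\cR(a,b,a',b')=-\big(D^2H(Hb,Hb')\big)(a,a'),\qquad a,b,a',b'\in\ft,
\end{equation}
where $D$ denotes differentiation in $y$.

The Fubini--Study metric on the dense open set
$\Delta\times\ft/\Lambda\subset\CP^n$ corresponds to
\begin{equation}\label{eq:FS}
u_0=\sum y_i\log y_i,\qquad
H_0(a,a)=\sum y_ia_i^2-\Big(\sum y_ia_i\Big)^2 .
\end{equation}
Similarly, in the coordinates $2\sqrt{y_i}\,e^{\sqrt{-1}\theta_i/2}$, the round
metric of curvature $1/4$ on
$\Delta\times\R^N/\hat\Lambda\subset S^{2n+1}$ is
$$D^2u_0(dy,dy)+\hat H_0(d\theta,d\theta),\qquad \hat H_0(a,a)=\sum y_ia_i^2 .$$

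\medskip
We use two theorems about complex curves. The first is due to Simons [S].
The second is Max Noether's theorem (see [GH]), together with the elementary
case of genus two.

\begin{thm}\label{thm:simons}
The second variation of area of a closed immersed holomorphic curve in a
K\"ahler manifold is a positive multiple of $\int|\bar\partial s|^2$, where the
normal field $s$ is regarded as a section of the holomorphic normal bundle.
\end{thm}

\begin{thm}\label{thm:noether}
Let $\Sigma$ be a closed Riemann surface with canonical bundle $K$. If $\Sigma$
has genus two, or has genus at least three and is not hyperelliptic, then
$H^0(K^2)$ is spanned by products of pairs of elements of $H^0(K)$.
\end{thm}

Theorem \ref{thm:simons} follows from a local identity and Stokes' theorem.
It therefore applies equally to a multivalued holomorphic immersion into
$\C^w$ whose branches differ by translations.

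\medskip
A {\it design of size $N$ in $\R^d$} will mean a list of points
$X_1,\dots,X_N$ on the sphere $|X|^2=d$, together with weights
$p\in\Delta$, such that $\sum p_iP(X_i)$ equals the average of $P$ over the
sphere for every polynomial $P$ of degree at most four (compare [DGS]).
The nonzero averages of the coordinates $X^j$ are determined by
$$\overline{(X^j)^2}=1,\qquad \overline{(X^j)^4}=\frac{3d}{d+2},\qquad
\overline{(X^j)^2(X^k)^2}=\frac d{d+2}\quad(j\neq k).$$
Points may be repeated, so a design of size $N$ gives designs of all larger
sizes. We use three examples.
\begin{enumerate}
\item For any $d$, spread weight $2/(d+2)$ equally over the points
$\pm\sqrt d\,e_j$ and weight $d/(d+2)$ equally over the points
$(\pm1,\dots,\pm1)$. The size is $2^d+2d$.
\item For $d=3$, take the $12$ vertices of an icosahedron, with equal weights.
\item For $d=4$, take four points of the sphere in $\C^2$ whose images under
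the Hopf map form a regular tetrahedron, and multiply them by the fifth roots
of unity. These $20$ points, with equal weights, form a design. Indeed,
consider a monomial in $z,\bar z$ of degree at most four. If it is not
invariant under the circle, both of its averages vanish. If it is invariant,
it is a polynomial of degree at most two on $S^2$, and the tetrahedron
averages such polynomials exactly.
\end{enumerate}

\section{\bf The Results}
We first change the standard metrics near one torus orbit. The curvature stays
positive, but the volume element in a certain $d$-dimensional direction along
the orbits acquires a local minimum.

\begin{lem}\label{lem:local}
Suppose that $d\geq3$ and that there is a design of size $N=n+1$ in $\R^d$,
with weights $p\in\Delta$. Then there are a $d$-dimensional subspace
$\xi\subset\ft$ and a smooth function $u$ on $\Delta$, with positive definite
Hessian and equal to $u_0$ outside a compact set, such that:
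\begin{enumerate}
\item $g_u$ has positive K\"ahler curvature operator;
\item $\log\det(H(y)|_\xi)$ has a nondegenerate local minimum at $y=p$.
\end{enumerate}
There are also a $d$-dimensional subspace $\xi\subset\R^N$ and inner products
$\hat H(y)$ on $\R^N$, equal to $\hat H_0(y)$ outside a compact set, such that
$\hat g=D^2u_0+\hat H$ has positive curvature operator and {\rm (2)} holds for
$\hat H$.
\end{lem}

\begin{proof}
Regard elements of $\R^N$ as functions on $\{1,\dots,N\}$. Put
$\E a=\sum p_ia_i$ and $\langle a,b\rangle=\E(ab)$. Identify $\ft$ with the
functions of mean zero, so that $H_0(p)=\langle\cdot,\cdot\rangle$. Write
$y_i=p_i(1+\kappa_i)$, where $\E\kappa=0$, and put $r=|\kappa|$. Let $\xi$ be
the span of the coordinate functions $i\mapsto X_i^j$, $1\le j\le d$, of the
design. These functions are orthonormal and have mean zero. Since $d\geq3$ we
can fix $t$ with
\begin{equation}\label{eq:t}
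\frac2{d+2}<t<\frac12 .
\end{equation}

Consider first the potential $u_0-\tau r^4/8$ near $p$, where
$0\leq\tau\leq t$. The Hessian of $r^4/8$ is
$\frac12r^2I+\kappa\otimes\kappa$. By \eqref{eq:FS}, the inverse Hessian of
this potential is
\begin{equation}\label{eq:H}
H(a,a)=|a|^2+\E(\kappa a^2)-(1-\tau)\langle\kappa,a\rangle^2
+\tfrac\tau2r^2|a|^2+O(r^3).
\end{equation}
By \eqref{eq:curv}, its curvature at $p$ in an orthonormal basis is
$$\cR_{jklq}=(1-\tau)(\delta_{jk}\delta_{lq}+\delta_{jq}\delta_{lk})
-\tau\,\delta_{jl}\delta_{kq}.$$
For Hermitian $\gamma$ this gives
\begin{equation}\label{eq:pos}
\begin{split}
\sum\cR_{jklq}\gamma^{jk}\gamma^{lq}
&=(1-\tau)\big((\tr\gamma)^2+|\gamma|^2\big)-\tau\sum(\gamma^{jk})^2\\
&\geq(1-2t)|\gamma|^2 .
\end{split}
\end{equation}

Choose a smooth $\chi_0\colon\R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to
$0$ on $[-1,\infty)$. For large $\lambda$ set
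$$\chi(r)=\chi_0(\lambda^{-1}\log r),\qquad u=u_0-\tfrac t8\chi(r)r^4 .$$
Then $\chi=1$ near $p$, $\chi=0$ for $r\geq e^{-\lambda}$, and
$r^j\chi^{(j)}(r)=O(1/\lambda)$ for $1\leq j\leq4$. Let $y$ be a point with
$r\leq e^{-\lambda}$, and put $\tau=t\chi(r(y))$. The derivatives of $u$ at
$y$ of orders two, three and four differ by $O(1/\lambda)$, uniformly in $y$,
from those of $u_0-\tau r^4/8$ at $p$. The curvature is a continuous function
of these derivatives. So for large $\lambda$ the Hessian of $u$ is positive
definite, and (1) follows from \eqref{eq:pos}.

Near $p$, formula \eqref{eq:H} holds with $\tau=t$. Write
$H|_\xi=I+h_1+h_2+O(r^3)$, with $h_j$ homogeneous of degree $j$ in $\kappa$.
Let $\kappa'$ be the orthogonal projection of $\kappa$ to $\xi$. Let
$\kappa''$ be its projection to the space of functions $X^TSX$, where $S$ is
symmetric and trace-free. These two spaces are orthogonal, because the third
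moments of the design vanish. We have
$$h_1=\E(\kappa XX^T),\qquad \tr h_1=d\,\E\kappa=0,\qquad
\tr h_2=\tfrac{td}2r^2-(1-t)|\kappa'|^2 .$$
The fourth moments give $\E(X^TSX)^2=\frac{2d}{d+2}|S|^2$ for trace-free $S$.
Since $\tr(h_1S)=\langle\kappa,X^TSX\rangle$, it follows that
$|h_1|^2=\frac{2d}{d+2}|\kappa''|^2$. Therefore
\begin{equation}\label{eq:det}
\log\det(H|_\xi)=\frac{td}2r^2-(1-t)|\kappa'|^2-\frac d{d+2}|\kappa''|^2+O(r^3).
\end{equation}
By \eqref{eq:t} we have $1-t<d/(d+2)<td/2$. As
$|\kappa'|^2+|\kappa''|^2\leq r^2$, the quadratic part of \eqref{eq:det} is
positive definite. This proves (2).

For the sphere take the same $\xi$ and put
$\hat H=(1+\frac t2\chi(r)r^2)\hat H_0$. The expansion of
$\log\det(\hat H|_\xi)$ is \eqref{eq:det} with the term in $\kappa'$ omitted,
so (2) holds. To check the curvature, consider the factor $1+\frac\tau2r^2$.
It leaves the one-jet of the metric unchanged over $p$. It changes the second
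derivatives there by $\tau\,g_{\rm hor}\otimes g_{\rm ver}$, where
$g_{\rm hor}$ and $g_{\rm ver}$ are the two summands of the metric. Hence it
changes the curvature operator by $-\tau/2$ times the projection onto the span
of the products of a horizontal and a vertical vector. The resulting
eigenvalues are $\frac14$ and $\frac14-\frac\tau2\geq\frac14(1-2t)$.
Comparing two-jets as before, we find that $\hat g$ has positive curvature
operator for large $\lambda$.
\end{proof}

Next we describe the submanifolds that will be placed in the direction $\xi$.
A {\it model of rank $d$} is a closed, connected, oriented $k$-manifold
$\Sigma$ with a closed $\R^d$-valued one-form $\alpha$ of one of the following
two kinds.
\begin{enumerate}
\item[(a)] $\Sigma=\R^d/\Z^d$, $\alpha=dx$ and $k=d\geq3$.
\item[(b)] $\Sigma$ is a Riemann surface of genus $g\geq2$, $k=2$, $d=2w\geq4$
and $\alpha=(\omega_1,\dots,\omega_w)$ takes values in $\C^w=\R^d$. Here the
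$\omega_j$ are holomorphic one-forms with
$\frac{\sqrt{-1}}2\int\omega_j\wedge\bar\omega_l=\delta_{jl}$ and
\begin{equation}\label{eq:onto}
\omega_1H^0(K)+\dots+\omega_wH^0(K)=H^0(K^2).
\end{equation}
\end{enumerate}
By \eqref{eq:onto} the $\omega_j$ have no common zero. So in both cases
$\alpha$ is locally the differential of a minimal immersion, and the induced
metric, normal bundle and second variation are defined on $\Sigma$.

By Theorem \ref{thm:noether}, every surface of genus two gives a model of
rank $4$. In each genus $g\geq3$ there is a model of rank $6$ or $8$. To see
this, take a surface of genus $g$ with a meromorphic function $x$ of degree
three. Such a surface is not hyperelliptic. Splitting $x_*K$ into line bundles
over $\CP^1$ gives the classical basis
$$\phi,\ x\phi,\ \dots,\ x^a\phi,\quad \psi,\ x\psi,\ \dots,\ x^b\psi
\qquad(a,b\geq0,\ a+b=g-2)$$
of $H^0(K)$. Each product of two basis elements can be rewritten as the product
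of a basis element with one of $\phi$, $x^a\phi$, $\psi$, $x^b\psi$. By
Theorem \ref{thm:noether}, an orthonormal basis of the span of these forms
satisfies \eqref{eq:onto}.

\begin{lem}\label{lem:model}
Let $(\Sigma,\alpha)$ be a model of rank $d$, and regard $\R^d$ as a subspace
of a Euclidean space $E$.
\begin{enumerate}
\item The second variation $Q$ of $\alpha$ in $E$ is nonnegative. Its null
space consists of the normal parts of constant vectors.
\item For every inner product $G$ on $E$ and every $C^1$ map
$\nu\colon\Sigma\to E$,
$$\vol_G(\alpha+d\nu)\geq\vol(\alpha)\,\big(\det G|_{\R^d}\big)^{k/(2d)}.$$
\end{enumerate}
Here $\vol_G(\beta)$ is the volume of $\Sigma$ for the possibly degenerate
metric $G(\beta,\beta)$.
\end{lem}

\begin{proof}
(1) The directions orthogonal to $\R^d$ split off, and on them $Q$ is the
Dirichlet integral. This settles case (a). In case (b), by Theorem
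\ref{thm:simons}, it remains to find the holomorphic sections of the normal
bundle $\mathcal N$ in the sequence
$$0\to T\Sigma\to\mathcal O^w\to\mathcal N\to0 .$$
The map $H^1(T\Sigma)\to H^1(\mathcal O)^w$ is Serre dual to the
multiplication map in \eqref{eq:onto}, so it is injective. Thus every section
of $\mathcal N$ comes from $H^0(\mathcal O^w)=\C^w$.

(2) By Stokes' theorem, the integral over $\Sigma$ of a constant $k$-form
evaluated on $\alpha+d\nu$ is its pairing with a $k$-vector $Z$ that does not
depend on $\nu$. In case (a), $Z=e_1\wedge\dots\wedge e_d$. The volume is at
least the $G$-length of $Z$, which is $(\det G|_{\R^d})^{1/2}$.

In case (b), $Z=\sum e_{2j-1}\wedge e_{2j}$ and $\vol(\alpha)=w$. In a suitable
$G$-orthonormal basis of $\R^d$ we have
$Z=\sum\mu_j\,e'_{2j-1}\wedge e'_{2j}$ with $\mu_j>0$. Computing $Z^w$ in both
bases gives $\prod\mu_j=(\det G|_{\R^d})^{1/2}$. By the Wirtinger inequality
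the area is at least $\sum\mu_j\geq w(\prod\mu_j)^{1/w}$.
\end{proof}

We now divide the torus by its subgroup of $m$-torsion points. The next lemma
finds a stable minimal submanifold in the regular part of the resulting
orbifold. The proof is a Lyapunov--Schmidt reduction. A reduction in the same
spirit is used in [O] for closed geodesics in collapsing K3 surfaces.

\begin{lem}\label{lem:orbifold}
Let $B\subset\Delta$ be open, with a Riemannian metric $b$. Let $H(y)$,
$y\in B$, be a smooth family of inner products on a vector space $E$, and let
$\Gamma\subset E$ be a lattice. Suppose that $\xi\subset E$ has dimension $d$
and that $\log\det(H(y)|_\xi)$ has a nondegenerate local minimum at $p\in B$.
Let $(\Sigma,\alpha)$ be a model of rank $d$.

Then for all large integers $m$ there is a stable minimal immersion
$$f\colon\Sigma\to\big(B\times E/m^{-1}\Gamma,\ b+H\big).$$
The angle between its tangent vectors and the fibers tends uniformly to zero as
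$m\to\infty$. If $b_1(\Sigma)<\dim E$ then $f$ can be taken to be an embedding.
\end{lem}

\begin{proof}
Give $E$ the inner product $H(p)$ and identify $\R^d$ isometrically with $\xi$.
Give $\Sigma$ the metric induced by $\alpha$. The space $\mathcal H$ of
$E$-valued harmonic one-forms contains $\alpha$, and taking periods identifies
it with $\operatorname{Hom}(H_1(\Sigma;\Z),E)$. Let $\mathcal X$ be the space
of $C^{2,1/2}$ pairs $(\eta,\nu)$ such that $\eta\colon\Sigma\to V$ has mean
zero, and $\nu\colon\Sigma\to E$ is normal to $\alpha$ and $L^2$-orthogonal to
the null space of $Q$.

For $(\e,\beta,y)\in\R\times\mathcal H\times B$ near $(0,\alpha,p)$ and small
$(\eta,\nu)\in\mathcal X$, let $\cA(\e,\beta,y,\eta,\nu)$ be the volume of
$\Sigma$ in the metric
$$b_{y+\e\eta}(d\eta,d\eta)+H_{y+\e\eta}(\beta+d\nu,\beta+d\nu).$$
This is a smooth function of all its arguments, including at $\e=0$.

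When $(\e,\beta,y)=(0,\alpha,p)$, the origin of $\mathcal X$ is a critical
point of $\cA$, with Hessian $\int|d\eta|^2+Q(\nu)$. By Lemma
\ref{lem:model}(1) this elliptic form is coercive on $\mathcal X$ in the $H^1$
norm. Hence the Euler--Lagrange operator, projected in $L^2$ to the $C^{0,1/2}$
version of $\mathcal X$, has invertible linearization. The implicit function
theorem gives a unique small critical point $(\eta,\nu)\in\mathcal X$,
depending smoothly on $(\e,\beta,y)$, and the Hessian on $\mathcal X$ remains
coercive there. When $\e=0$ the functional is even in $\eta$, so $\eta=0$ by
uniqueness.

Let $W(\e,\beta,y)$ be the critical value. By Lemma \ref{lem:model}(2),
$$W(0,\alpha,y)\geq\vol(\alpha)\,\big(\det H(y)|_\xi\big)^{k/(2d)},$$
with equality at $y=p$. So $p$ is a nondegenerate local minimum of
$W(0,\alpha,\cdot)$. For $(\e,\beta)$ near $(0,\alpha)$ it continues smoothly
to a nondegenerate local minimum $y$ of $W(\e,\beta,\cdot)$. The corresponding
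triple $(y,\eta,\nu)$ is a critical point of $\cA(\e,\beta,\cdot)$ on
$B\times\mathcal X$. The Hessian there is positive definite, because it is so
on $\mathcal X$ and its Schur complement is $D_y^2W$.

Fix $\beta$ near $\alpha$ and a positive integer $l$ such that $l\beta$ has
periods in $\Gamma$. For large $m$ put $\e=l/m$. Then $\e\beta$ has periods in
$m^{-1}\Gamma$, and
$$f=\Big(y+\e\eta,\ \e\int(\beta+d\nu)\Big)$$
is a well-defined immersion, of volume $\e^k\cA$. The statement about angles
holds because $\eta\to0$ in $C^1$ as $\e\to0$.

Varying $(y,\eta,\nu)$ in $B\times\mathcal X$ gives the variation fields
$(\dot y+\e\dot\eta,\e\dot\nu)$. We claim that every vector field along $f$ is
the sum of such a field, a tangent field and a constant vector in $E$. As
$\e\neq0$, the first component $\dot y+\e\dot\eta$ is arbitrary. Modulo tangent
fields, the second component can be projected to the normal bundle of $\alpha$
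along the image of $\beta+d\nu$. This projection is close to the orthogonal
one. So the projections of the constant vectors, together with the fields
$\dot\nu$, still span all sections of that bundle. This proves the claim.

Volume is invariant under reparametrization and under translation in $E$.
Hence the first variation of $f$ vanishes on all fields. Thus $f$ is minimal,
and it is smooth by elliptic regularity. Tangent fields and translations then
lie in the null space of the second variation. The claim now shows that $f$ is
stable.

Finally suppose that $b_1(\Sigma)<\dim E$. We can choose $\beta$ and $l$ so
that the period map $P$ of $l\beta$ takes $H_1(\Sigma;\Z)$ isomorphically onto
a direct summand of $\Gamma$. Indeed, start from any choice and pick integral
bases with $Pe_j=d_j\gamma_j$, where $d_j\in\Z$. For a large integer $q$,
replace $l$ by $ql$ and $P$ by the map $e_j\mapsto qd_j\gamma_j+\gamma_{j+1}$.
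This map has the required property, and $\beta$ changes by $O(1/q)$.

With this $\beta$ fixed, let
$F_\e=\int(\beta+d\nu)\colon\Sigma\to E/l^{-1}\Gamma$. The argument above shows
that $F_0$ is a minimal immersion into a flat torus, so $dF_0$ is harmonic for
the metric it induces. Up to translation, $F_0$ is therefore the Albanese map
of that metric followed by the homomorphism of tori induced by $P/l$. This
homomorphism is injective. In case (b) the Albanese map is the Abel--Jacobi
embedding. In case (a) it is an immersion between $d$-tori inducing an
isomorphism on $H_1$, hence a diffeomorphism. So $F_0$ is an embedding. Then
$F_\e$ is an embedding for small $\e$, and so is $f$.
\end{proof}

The orbifolds have cone angle $2\pi/m$ along the coordinate hyperplanes.
We now remove these singularities without disturbing the region that
contains $f$.

\begin{lem}\label{lem:smooth}
Let $g_u$, $\hat g$ and $p$ be as in Lemma \ref{lem:local}. There is a
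neighborhood $B$ of $p$ such that the following hold for every integer
$m\geq2$.
\begin{enumerate}
\item $(B\times\ft/m^{-1}\Lambda,\,g_u)$ is holomorphically isometric to an
open subset of $\CP^n$, equipped with a K\"ahler metric of positive K\"ahler
curvature operator.
\item $(B\times\R^N/m^{-1}\hat\Lambda,\,\hat g)$ is isometric to an open subset
of $S^{2n+1}$, equipped with a metric of positive curvature operator.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $c>0$ so that $B=\{y\in\Delta:y_i>3c\text{ for all }i\}$ contains $p$
and the supports of $u-u_0$ and $\hat H-\hat H_0$. Round off the corner of
$\min\{m(s-c),s\}$ to obtain a smooth concave function $h$ on $[c,\infty)$,
equal to $m(s-c)$ near $c$ and to $s$ for $s\geq3c$. Then $h'\geq1$ and
$h(s)\leq s$.

The metric $ds^2/h+h\,d\theta^2$, with $\theta$ of period $4\pi/m$, closes up
smoothly at $s=c$, where it is flat. It is a rotationally symmetric conformal
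metric on $\C$. Its Gauss curvature is $-h''/2\geq0$, and the Hessian of $s$
is $h'/2$ times the metric. Give $\C^N$ the product of $N$ copies of this
metric, with coordinates $(y_i,\theta_i)$. The product has nonnegative
curvature operator, and $\sum y_i$ is strictly convex.

The hypersurface $S=\{\sum y_i=1\}$ meets each ray from the origin once,
transversally, so it is diffeomorphic to $S^{2n+1}$. By the Gauss equation it
has positive curvature operator. Over $B$ its metric is $D^2u_0+\hat H_0$.
Replacing $\hat H_0$ by $\hat H$ there proves (2).

The quotient of $S$ by the free diagonal circle action is a K\"ahler
reduction. It is $(\C^N\setminus\{0\})/\C^*=\CP^n$ with a smooth K\"ahler
metric. On the dense set where all $y_i>c$, this metric is $g_v$, where
$v=\sum F(y_i)$, $F''=1/h$ and $F(s)=s\log s$ for $s\geq3c$. Writing
$h_i=h(y_i)$, the inverse Hessian of $v$ is
$$H(a,a)=\sum h_ia_i^2-\frac{(\sum h_ia_i)^2}{\sum h_i}.$$
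At a given point, represent each $a\in\ft$ by the vector with
$\sum h_ia_i=0$. Then $(Ha)_i=h_ia_i$, and \eqref{eq:curv} gives
$$\cR(a,b,a',b')=-\sum h_i''h_i^2\,a_ib_ia_i'b_i'
+\frac{L(a,b)L(a',b')+L(a,b')L(a',b)}{\sum h_i},$$
where $L(a,b)=\sum h_i'h_ia_ib_i$. The first term is nonnegative on Hermitian
matrices. We also have $L\geq H$ and $\sum h_i\leq1$. Consequently
$$\sum\cR_{jklq}\gamma^{jk}\gamma^{lq}\geq|\gamma|_L^2\geq|\gamma|_H^2 .$$
This uniform lower bound extends by continuity to all of $\CP^n$.

Over $B$ we have $v=u_0$, and we replace $v$ by $u$ there. The curvature
remains positive by Lemma \ref{lem:local}. The gradient of the new potential is
still a diffeomorphism onto $\ft$, and it is unchanged outside a compact set.
So the holomorphic coordinates $x+\sqrt{-1}\,\theta$ identify the new complex
manifold with $\CP^n$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
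Let $\Sigma$ and $n$ be as in one of the following cases:
\begin{enumerate}
\item[(i)] $\Sigma$ is the closed oriented surface of genus two and $n\geq19$;
\item[(ii)] $\Sigma$ is a closed oriented surface of genus $g\geq3$ and
$n\geq271$;
\item[(iii)] $\Sigma$ is a torus of dimension $d\geq3$ and $n\geq2^d+2d-1$,
or $d=3$ and $n\geq11$.
\end{enumerate}
Then there are a K\"ahler metric on $\CP^n$ with positive K\"ahler curvature
operator and a strictly stable, totally real minimal immersion
$f\colon\Sigma\to\CP^n$ for this metric. In particular the metric has positive
sectional and bisectional curvature. The map $f$ is an embedding in cases
{\rm (i)} and {\rm (iii)}, and in case {\rm (ii)} when $n>2g$.
\end{thm}

\begin{proof}
The manifold $\Sigma$ carries a model of rank $4$ in case (i), of rank $6$ or
$8$ in case (ii), and of rank $d$ in case (iii). The bound on $n$ ensures that
there is a design of size $n+1$ in the corresponding dimension. Take $u$ from
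Lemma \ref{lem:local} and $B$ from Lemma \ref{lem:smooth}. For large $m$, Lemma
\ref{lem:orbifold} gives a stable minimal immersion $f$ into
$B\times\ft/m^{-1}\Lambda$, which is an embedding if $b_1(\Sigma)<n$. Its
tangent spaces are nearly tangent to the lagrangian fibers, so it is totally
real. By Lemma \ref{lem:smooth} we may regard $f$ as a stable minimal immersion
into $\CP^n$, for a K\"ahler form $\omega$ with positive K\"ahler curvature
operator.

It remains to remove the Jacobi fields. Choose a point of $f(\Sigma)$ with the
least number of preimages. Every nearby point of the image must lie on all the
sheets through this point. So the image is a submanifold in some neighborhood
$U$. Let $\rho$ be the distance to this submanifold. Let $\zeta\geq0$ be a
cut-off function, positive at the chosen point, with support in $U$ small
enough that $\zeta\rho^2$ is smooth. For small $\delta>0$ the form
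$$\omega+\delta\sqrt{-1}\,\partial\bar\partial(\zeta\rho^4)$$
is K\"ahler with positive K\"ahler curvature operator. The metric changes by
$O(\rho^2)$, so $f$ is still minimal.

The change in the squared length of a vector $Y$ is a positive constant times
$\nabla^2(\zeta\rho^4)(Y,Y)+\nabla^2(\zeta\rho^4)(JY,JY)$. If $s$ is a normal
vector then, at the point $\exp(\sigma s)$,
$$\nabla^2(\zeta\rho^4)(Y,Y)
=\sigma^2\zeta\,\big(4|s|^2|Y^\perp|^2+8\langle s,Y\rangle^2\big)+O(\sigma^3).$$
Since $f$ is totally real, $(JY)^\perp\neq0$ for every nonzero tangent vector
$Y$. So the second variation increases by at least a positive constant times
$\int\zeta|s|^2$. A field on which the new second variation vanishes is
therefore a Jacobi field for the old metric that vanishes on an open set.
By unique continuation it is zero.
\end{proof}

Energy is at least area, with equality for conformal maps. So a stable minimal
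surface, with its induced conformal structure, is a stable harmonic map.

\begin{cor}\label{cor:harmonic}
For every $g\geq2$ there is a stable harmonic map, from a closed Riemann
surface of genus $g$ to a compact K\"ahler manifold of positive sectional
curvature, that is neither holomorphic nor antiholomorphic.
\end{cor}

\noindent{\bf Remark:} By the implicit function theorem, the conclusion of
Theorem \ref{thm:main} holds for all K\"ahler metrics sufficiently
$C^\infty$-close to the one constructed. Thus holomorphicity cannot be
recovered by assuming that the metric is generic.

\medskip
The Riemannian version has the same proof.

\begin{thm}\label{thm:sphere}
For $\Sigma$ and $n$ as in Theorem \ref{thm:main}, there is a metric of
positive curvature operator on $S^{2n+1}$ for which $\Sigma$ has a strictly
stable minimal immersion. It is an embedding in the same cases.
\end{thm}

\begin{proof}
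Apply Lemma \ref{lem:orbifold} to $\hat g$, with $E=\R^N$ and
$\Gamma=\hat\Lambda$, and then apply Lemma \ref{lem:smooth}(2). This gives a
stable minimal immersion. With $\zeta$ and $\rho$ as above, multiply the metric
by $1+\delta\zeta\rho^2$ for small $\delta>0$. The immersion stays minimal and
the curvature operator stays positive. The second variation increases by a
positive multiple of $\int\zeta|s|^2$, and so becomes positive definite.
\end{proof}

\noindent{\bf Remark:} We do not claim that the bounds on $n$ are sharp, and
the construction says nothing about $\CP^2$ or $\CP^3$. Also, the smoothing in
Lemma \ref{lem:smooth} creates large curvature. Theorem \ref{thm:sphere}
therefore does not decide the conjecture of [LS] on simply connected
quarter-pinched manifolds. It does show that pinching cannot be replaced there
by positivity of the curvature operator, even for oriented surfaces.

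\section{\bf The Motivating Idea}
Lawson and Simons destabilize a non-complex submanifold of $\CP^n$ by averaging
the second variation over all holomorphic vector fields. After division by a
large finite subgroup of the torus, the only such fields that descend are those
generating the complexified torus. In the quotient the orbits are very small.
For a submanifold modelled on a rigid minimal submanifold of an orbit, every
deformation other than a translation then has a large positive second
variation. Stability is thus decided by one function on the simplex $\Delta$.

For the Fubini--Study metric itself, which is the case $t=0$ of
\eqref{eq:det}, the volume element in the direction $\xi$ has no local minimum
at $p$. The quartic term in Lemma \ref{lem:local} creates one as soon as
$t>2/(d+2)$, while the curvature stays positive for $t<1/2$. These two
conditions are compatible exactly when $d>2$. A flat two-torus therefore just
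fails. A surface of genus two, however, spans its four-dimensional Jacobian,
and by the Wirtinger inequality its area is controlled by the volume of that
torus. This allows a two-dimensional surface to use the inequality for $d=4$.

As in [MW], the decisive estimate is made on the orbifold, away from its
singular set. There the return to smooth metrics relies on Kobayashi's
convergence theorem. Here it relies on the cone angles being less than $2\pi$,
so that rounding them off preserves positive curvature.

\section{\bf Stability and Holomorphicity in Low Genus}
We finish by showing that the genus in Theorem \ref{thm:main} and Corollary
\ref{cor:harmonic} cannot be lowered. The argument is that of Siu and Yau [SY].
We include it to make clear that it covers the torus as well as the sphere.

\begin{thm}\label{thm:SY}
Let $\Sigma$ be a closed Riemann surface of genus zero or one, and let $M$ be a
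K\"ahler manifold of positive bisectional curvature. Then every stable harmonic
map $f\colon\Sigma\to M$ is holomorphic or antiholomorphic.
\end{thm}

\begin{proof}
In a local holomorphic coordinate $z$, write $f_z=f'+f''$, with $f'$ of type
$(1,0)$ and $f''$ of type $(0,1)$ in $f^*TM\otimes\C$. Since $f$ is harmonic
and $J$ is parallel, $\nabla_{\bar z}f'=\nabla_{\bar z}f''=0$. Let
$\mathrm{Rm}$ denote the curvature operator of $M$. By the complex form of the
second variation of energy [MM], stability gives
$$\int_\Sigma\big\langle\mathrm{Rm}(s\wedge f_z),
\overline{s\wedge f_z}\big\rangle\,|dz|^2
\leq\int_\Sigma|\nabla_{\bar z}s|^2\,|dz|^2$$
for every section $s$ of $f^*TM\otimes\C$.

As the genus is at most one, $\Sigma$ has a nonzero holomorphic vector field
$a(z)\,\partial/\partial z$. Take $s=af'$, so that the right side vanishes.
The operator $\mathrm{Rm}$ annihilates two-vectors of type $(2,0)$. So the
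integrand on the left is the unnormalized bisectional curvature of $s$ and
$\overline{f''}$, and it is positive wherever both are nonzero. It follows that
$|f'|\,|f''|\equiv0$. Since $f'\,dz$ and $f''\,dz$ are holomorphic sections,
one of them vanishes identically.
\end{proof}

Combining this with Corollary \ref{cor:harmonic} gives a complete answer in
terms of the genus. The statement ``every stable harmonic map from a closed
Riemann surface of genus $g$ to a compact K\"ahler manifold of positive
bisectional curvature is holomorphic or antiholomorphic'' is true if and only
if $g\leq1$.

\begin{thebibliography}{BBdB}
\bibitem[A]{a} Abreu, M., K\"ahler geometry of toric manifolds in symplectic
coordinates, Fields Inst. Commun. {\bf 35} (2003) 1--24.
\bibitem[AM]{am} Arezzo, C. and Micallef, M., Minimal surfaces in flat tori,
Geom. Funct. Anal. {\bf 10} (2000) 679--701.
\bibitem[AMP]{amp} Arezzo, C., Micallef, M. and Pirola, G., Stable minimal
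surfaces of finite total curvature, Comm. Anal. Geom. {\bf 10} (2002) 11--22.
\bibitem[AN]{an} Arezzo, C. and La Nave, G., Minimal two spheres in
K\"ahler--Einstein Fano manifolds, Adv. Math. {\bf 191} (2005) 209--223.
\bibitem[BH]{bh} B\"ar, C. and Hanke, B., Local flexibility for open partial
differential relations, Comm. Pure Appl. Math. {\bf 75} (2022) 1377--1415.
\bibitem[BBdB]{bbdb} Burns, D., Burstall, F., de Bartolomeis, P. and
Rawnsley, J., Stability of harmonic maps of K\"ahler manifolds,
J. Differential Geom. {\bf 30} (1989) 579--594.
\bibitem[DGS]{dgs} Delsarte, P., Goethals, J. and Seidel, J., Spherical codes
and designs, Geom. Dedicata {\bf 6} (1977) 363--388.
\bibitem[FS]{fs} Fraser, A. and Schoen, R., Stability and largeness properties
of minimal surfaces in higher codimension, J. Eur. Math. Soc. (2025),
arXiv:2303.07423.
\bibitem[GH]{gh} Griffiths, P. and Harris, J., Principles of Algebraic
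Geometry, Wiley, New York, 1978.
\bibitem[G]{g} Guillemin, V., Kaehler structures on toric varieties,
J. Differential Geom. {\bf 40} (1994) 285--309.
\bibitem[LS]{ls} Lawson, H. B. and Simons, J., On stable currents and their
application to global problems in real and complex geometry, Ann. of Math.
{\bf 98} (1973) 427--450.
\bibitem[LW]{lw} Li, C. and Wang, Y., Holomorphicity and sharp systolic
estimates for stable minimal surfaces, arXiv:2611.41897.
\bibitem[MM]{mm} Micallef, M. and Moore, J. D., Minimal two-spheres and the
topology of manifolds with positive curvature on totally isotropic two-planes,
Ann. of Math. {\bf 127} (1988) 199--227.
\bibitem[MW]{mw} Micallef, M. and Wolfson, J., Area minimizers in a K3 surface
and holomorphicity, Geom. Funct. Anal. {\bf 16} (2006) 437--452.
\bibitem[O]{o} Oliveira, G., Electrostatics and geodesics on K3 surfaces,
arXiv:2302.08354.
\bibitem[ST]{st} Sagman, N. and Thalmaier, T.-R., Holomorphicity of stable
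minimal surfaces of low genus, arXiv:2605.04399.
\bibitem[S]{s} Simons, J., Minimal varieties in riemannian manifolds,
Ann. of Math. {\bf 88} (1968) 62--105.
\bibitem[SY]{sy} Siu, Y.-T. and Yau, S.-T., Compact K\"ahler manifolds of
positive bisectional curvature, Invent. Math. {\bf 59} (1980) 189--204.
\bibitem[TU]{tu} Torralbo, F. and Urbano, F., Index of compact minimal
submanifolds of the Berger spheres, Calc. Var. Partial Differential Equations
{\bf 61} (2022).
\end{thebibliography}

\end{document}
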